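\documentclass[reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\e{\mathrm e}
\newcommand\di{\mathrm d}
\newcommand\eps{\varepsilon}
\newcommand\cB{\mathcal B}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\prop}[1]{\smallskip\noindent\textbf{(#1)}}

\begin{document}

\title[Uniqueness of the delocalized energy]{Uniqueness of the delocalized energy in random Landau Hamiltonians with long-range disorder}
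\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum Hall transition is sharp for Landau Hamiltonians with a weak, bounded, self-similar random potential whose covariance decays like a small power $|x|^{-a}$. Each of the lowest $N$ Landau bands contains exactly one energy of dynamical delocalization, and there is exponential dynamical localization at all other energies of the band. The Hall conductance jumps at this energy only, and the localization length diverges there with critical exponent $2/a$.
\end{abstract}

\maketitle

\section{Introduction}

We show that, for a class of random Landau Hamiltonians, the transition between two quantum Hall plateaus takes place at a single energy. Each of the first $N$ Landau bands contains an energy $E_n$ with nontrivial transport, and every other energy in the band is exponentially and dynamically localized. Thus the spectrum in these bands is pure point, and the Hall conductance is a step function with one jump per band. Up to logarithms, the localization length is $|E-E_n|^{-\nu}$. The potentials are bounded, smooth and ergodic. They are sums of independent Anderson potentials on a geometric sequence of scales, their covariance decays like $|x|^{-a}$ for a small $a>0$, and $\nu=2/a$.

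That the extended states of a Landau band might occupy just one energy was suggested soon after the discovery of the effect \cite{T,Tr}. In a strong field an electron drifts along level lines of the potential, and these percolate at one level only. Chalker and Coddington \cite{CC} added tunnelling and interference at the saddle points, and found numerically a single critical point. For slowly decaying correlations the criterion of Weinrib and Halperin \cite{WH} predicts $\nu=2/a$; numerical studies of the quantum Hall case are in \cite{CRSR,SMK}.

On the mathematical side, localization is known near the band edges \cite{CH,Wa,GK3}, and a jump of the Hall conductance forces a localization length to diverge somewhere \cite{BES}. Germinet, Klein and Schenker \cite{GKS} proved that each band contains \emph{at least} one energy of dynamical delocalization, and that these energies approach the Landau level as the field grows. At fixed parameters their theorem allows a whole interval of delocalized energies, and so do its extensions \cite{GKS2,PRR}. The only uniqueness result we know of concerns point impurities \cite{DMP}, where the Landau levels remain eigenvalues of infinite multiplicity and the localization length stays bounded. Without magnetic field, the recent preprint \cite{O} obtains pure point spectrum for the two-dimensional lattice Anderson model at every disorder. Its central inequality requires a symmetric scattering matrix, that is, time reversal invariance.

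We do not prove uniqueness for short-range potentials, which remains open. Our exponent $a$ is small, and the nested structure of the potential is used.

The proof is a renormalization argument. At each scale there is a window of local Fermi energies, below which the medium is an insulator with the Landau level empty (``white''), and above which it is an insulator with the level full (``black''). Nothing is known inside the window (``gray''). The next layer of the potential colors large cells at random. Classical percolation alone would reproduce a window of the same width. We show that interference contracts it by a fixed factor. There are three ingredients.

(1) A calculus of conductances between absorbing contacts, with constants independent of the scale. We use the device of \cite{O} of removing a contact by a Cauchy distributed shift of the potential; long-range disorder makes such shifts almost measure preserving. Conductances in series multiply, up to a factor $3/2$. This is a form of the scaling law of \cite{ATAF}, and refines a weak-$L^1$ bound of \cite{AENSS}.

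(2) A wall between a black and a white region carries exactly one chiral channel, at every scale. Hence a gray cell at which four walls meet has conductance at most about $1/2$ in one of two directions. Since $\frac32\cdot\frac12<1$, a chain of such cells is a good barrier.

(3) These barriers act as an enhancement of critical percolation, in the sense of Aizenman and Grimmett \cite{AGr}. Each barrier leaks, so we need circuits that use only a bounded number of them. We obtain these by adapting Kesten's argument for the abundance of pivotal sites \cite{Ke}.

Section~\ref{sres} contains the model and the results. In Section~\ref{swin} we prove the contraction of the window, assuming a list of properties that are established in Sections~\ref{srules} and~\ref{sperc}. The main theorem is deduced in Section~\ref{sproof}.

\begin{notation}
$\Lambda_L(x)$ is the open square of side $L$ centered at $x$, $\Lambda_L=\Lambda_L(0)$, and $\chi_x$ is the characteristic function of $\Lambda_1(x)$. The Hilbert--Schmidt norm is $\norm{\cdot}_2$. A frame is the region between two nested rectangles.
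\end{notation}

\section{Model and results}\label{sres}

Let $H=H_B+V$ on $L^2(\R^2)$, where $H_B=(-i\nabla-\frac B2(x_2,-x_1))^2$ has the Landau levels $B_n=(2n-1)B$.

Fix an odd integer $M$ and set $L_k=M^{k+J}$, $k\ge0$, where $J$ is an absolute constant. Let $\Gamma=\{i\in\Z^2;\ i_1+i_2\text{ even}\}$. Take shifts $z_k$, uniformly distributed in $\Z^2/L_k\Gamma$, with $z_{k+1}\equiv z_k$ modulo $L_k\Gamma$. The \emph{$k$-bricks} are the rectangles
\[
z_k+L_k\bigl(i+[-1,1[\,\times[-\tfrac12,\tfrac12[\,\bigr),\qquad i\in\Gamma .
\]
They tile the plane, and their adjacency graph is the triangular lattice. Each is the union of two \emph{$k$-squares}. Since $M$ is odd, a $(k+1)$-square is a union of $k$-squares, and the center of a $(k+1)$-brick is the center of a $k$-brick.

The $k$-th \emph{layer} is the Anderson potential $V_k=\sum_b\omega_b\chi_b$, summed over the $k$-bricks. All the $\omega_b$, in all layers, are independent and uniform on $[-1,1]$. Fix an even, smooth probability density $\varphi$ supported in the unit disc, and put
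\begin{equation}
V=\varphi*\sum_{k\ge0}\eps_kV_k,\qquad \eps_0=\lambda/M,\qquad \eps_k=\lambda\theta^k\quad(k\ge1),
\end{equation}
with $\lambda>0$ and $\theta<1$. This potential is $\Z^2$-ergodic, since each finite set of layers is. It has mean zero and $|V|\le\bar\lambda:=\sum_k\eps_k$. For large $|x|$,
\begin{equation}
\E\{V(0)V(x)\}\asymp|x|^{-2/\nu},\qquad \nu:=\frac{\log M}{\log(1/\theta)} .
\end{equation}
We always take $\bar\lambda\le B/10$. As $V$ comes close to each constant in $[-\bar\lambda,\bar\lambda]$ on arbitrarily large squares, the almost sure spectrum is the union of the disjoint bands $\cB_n=[B_n-\bar\lambda,B_n+\bar\lambda]$.

As in \cite{GK5,GKS}, transport is measured by
\[
\mathcal M(p,\mathcal X,T)=\frac1T\int_0^\infty\E\norm{\langle x\rangle^{p/2}\e^{-itH}\mathcal X(H)\chi_0}_2^2\,\e^{-t/T}\,\di t ,
\]
where $0\le\mathcal X\in C_c^\infty(\R)$. The region $\Xi^{\rm DD}$ of dynamical delocalization is the set of energies whose local transport exponent, defined there in terms of $\mathcal M$, is positive. The \emph{localization length} $\xi(E)$ is the infimum of those $\xi\ge1$ for which
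\[
\E\norm{\chi_x(H-E-i\kappa)^{-1}\chi_0}_2^{2s}\le\e^{-|x|/\xi}\quad\text{for all }|x|\ge\xi,\ \ 0<\kappa\le1 .
\]
Here $s>0$ is a small absolute constant, fixed in Section~\ref{srules}.

\begin{theorem}\label{main}
There is an absolute constant $\theta_0\in[\frac12,1[$ with the following property. Let $B>0$, $N\in\N$ and $\theta\in[\theta_0,1[$. Let $\lambda>0$ be small enough, and then $M$ large enough. For each $n\le N$ there is an energy $E_n$ in the interior of $\cB_n$ such that:

\noindent\textbf{(i)} For every compact interval $I\subset\cB_n\setminus\{E_n\}$ there are $C,m>0$ with
\[
\E\Bigl\{\sup_{|f|\le1}\norm{\chi_xf(H)\chi_I(H)\chi_y}\Bigr\}\le C\e^{-m|x-y|}\quad\text{for all }x,y\in\Z^2 .
\]

\noindent\textbf{(ii)} There are $\beta,C>0$ such that $\mathcal M(p,\mathcal X,T)\ge T^{\beta p-C}$ for large $T$, whenever $p>0$ and $\mathcal X\equiv1$ near $E_n$.

\noindent\textbf{(iii)} For small $t=|E-E_n|>0$ we have
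\[
c\,t^{-\nu}|\log t|^{-1}\le\xi(E)\le C\,t^{-\nu}|\log t| .
\]
\end{theorem}

\begin{corollary}\label{cor}
For $n\le N$ we have $\Xi^{\rm DD}\cap\cB_n=\{E_n\}$, and $H$ has almost surely pure point spectrum in $\cB_n$. The Hall conductance equals $n-1$ at all Fermi energies of $\cB_n$ below $E_n$, and $n$ at all those above $E_n$.
\end{corollary}

\section{The contraction of the critical window}\label{swin}

We fix $n\le N$ and the shifts $z_k$. In this section $C$ and $c$ are absolute constants, and $M$ is large.

\subsection{Conductances}
For $k\ge1$ set $\eta_k=L_k^{-1/2}$ and $R_k=L_k/1000$. A \emph{$k$-background} is a function $v$, constant on $k$-squares, with $|v|\le B-\sum_{j<k}\eps_j$. Let
\[
H_v=H_B-B_n-\varphi*\Bigl(v+\sum_{j<k}\eps_jV_j\Bigr).
\]
By symmetry, $H-E$ has the law of $H_v$ with $v=E-B_n+\sum_{j\ge k}\eps_jV_j$.

A \emph{$k$-contact} is a function $\varphi*\sum c_b\chi_b\ge0$, where $b$ runs over bricks of the layers $k-1$ and $k-2$ and $|c_b|\le M\eta_k$. The basic example is $[S]=[S]_k=\eta_k\,\varphi*\chi_{S'}$, where $S'$ is the union of the $(k-1)$-bricks that meet $S$. Restrict $H_v$, with Dirichlet boundary condition, to a rectangle $\Lambda$ of diameter at most $L_{k+1}$. Given a source $A$, a drain $D$ and an unobserved absorber $U$, all of them $k$-contacts, put
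\begin{gather*}
G=(H_v-i(A+D+U))^{-1},\qquad g(A,D|U)=4\tr(DGAG^*),\\
\Psi(A,D|U)=\Psi_k(A,D|U)=\E\{g(A,D|U)^s\}.
\end{gather*}
The expectation is over the layers $j<k$, at fixed $v$. We omit $U$ if it is zero. Clearly
\begin{equation}\label{sub}
\Psi(A,D_1+D_2|U)\le\Psi(A,D_1|U+D_2)+\Psi(A,D_2|U+D_1),
\end{equation}
and similarly for the source.

The \emph{annulus} of size $R$ at $x$ has the cost
\[
\psi_k(x,R)=\Psi\bigl([\Lambda_R(x)],[\Lambda_{1.2R}(x)^c]\bigr),\qquad\text{computed in }\Lambda=\Lambda_{1.4R}(x).
\]
It depends only on $v$ in $\Lambda_{1.5R}(x)$. We say that it sits on a \emph{wall} if this square is contained in two adjacent $k$-squares, with values $v_-<v_+$, and $x$ is on their common side. A wall has a \emph{downstream direction} $d$, obtained by rotating the normal from $v_-$ to $v_+$ by a right angle, in a fixed sense determined in Section~\ref{srules}. The \emph{backward cost} $\psi_k^{\leftarrow}(x)$ is defined like $\psi_k(x,R_k)$, but with the absorber
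\[
U=\bigl[\{y\in\Lambda_{1.4R_k}(x);\ (y-x)\cdot d\ge R_k/4\}\bigr].
\]

Write $X\preceq Y$ for $X\le Y+O(M^{-20})$. The following properties are proved in Section~\ref{srules}. Frames are assumed to have width at least $R_k/100$.

\prop{MON} Up to $\preceq$, $\Psi(A,D|U)$ increases with $A$ and $D$, and decreases with $U$.

\prop{SYM} $\Psi(A,D)=\Psi(D,A)$.

\prop{LOC} Let $A+D+U\ge\eta_{k+1}$ on a frame, and let $\supp A$ lie on one side of it. Up to $\preceq$, $\Psi$ does not depend on $\Lambda,v,D,U$ on the other side. If $\supp D$ lies on the other side, then $\Psi\preceq0$.

\prop{SER} If a frame $F$ separates $\supp A$ from $\supp D$, then
\[
\Psi(A,D|U)\preceq(\tfrac32)^s\,\Psi(A,[F]|U)\,\Psi([F],D|U).
\]

\prop{COV} Let $\Omega$ be a polygonal region with $A\le[\Omega]$ and $\dist(\Omega,\supp D)\ge R_k$. Let $\Omega^\circ$ consist of its points at distance at least $R_k/5$ from $\partial\Omega$. Suppose that at most $M^3$ sets $S_j$ cover the $R_k/10$-neighborhood of $\partial\Omega$, and that $D_j\ge D$ and $U_j\le U+[\Omega^\circ]$. Then
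\[
\Psi(A,D|U)\preceq\sum\nolimits_j\Psi([S_j],D_j|U_j).
\]

\prop{WALL} For $0<w\le B/2$ there is $\alpha(w)>0$, depending also on $B$ and $N$, with the following property. If $v_-\le-w$, $v_+\ge w$ and $\sum_{j<k}\eps_j\le\alpha(w)$, then $\psi^\leftarrow_k(x)\preceq0$, and $|\psi_k(x,R)-1|\preceq0$ for $R\in\{R_k,100R_k\}$.

\smallskip
We call the terms in (COV) \emph{pieces}. By (LOC), an annulus that avoids the drain may serve as a piece.

We also need a statement on site percolation on the triangular lattice $\Gamma$, with each site white with probability $\frac12$. A \emph{pattern} is a coloring of a graph ball of radius $\rho$ in which a straight strip of non-white sites through the center cuts the ball into two connected white halves, both adjacent to the center. A \emph{$\Delta$-net} is a set of sites, called centers, at mutual distances at least $\Delta$ and with every site within $3\Delta$ of one of them. Mark the centers independently with probability $p_0$. A center is \emph{active} if it is marked and the ball around it shows the pattern. The following is proved in Section~\ref{sperc}.

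\prop{PERC} For each $\delta_*>0$ there is $m\in\N$ with this property. Given a pattern and $p_0>0$, for $\Delta$ large and then $\ell$ large, and for every $\Delta$-net, the frame $\Lambda_{1.15\ell}(x)\setminus\Lambda_{1.05\ell}(x)$ contains with probability at least $1-\delta_*$ a circuit around $x$ made of white sites and at most $m$ active centers.

\smallskip
The essential point is that $m$ depends neither on the pattern nor on $p_0$.

\subsection{The induction}
Fix $\delta\in\,]0,\frac1{30}]$ with
\[
\varrho:=(\tfrac34)^s(1+9\delta)<1 .
\]
Let $q\le\frac1{40}$ be a small absolute constant, and $w_k=q\eps_k$. We take $\lambda$ so small that $\lambda/(1-\theta)\le\min\{B/10,\alpha(B/2)\}$, so that $\bar\lambda$ obeys the same bound. Given $e_k^-$ and $e_k^+=e_k^-+w_k$, call a $k$-square \emph{white} if $v\le e_k^-$ on it, \emph{black} if $v\ge e_k^+$, and \emph{gray} otherwise.

\begin{theorem}\label{window}
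There are $e_k^\pm$, with $e_1^-=-w_1/2$ and $|e^-_{k+1}-e^-_k|\le w_k$, such that for all $k\ge1$, all $k$-backgrounds and all $x$:

\noindent\textbf{(a)} $\psi_k(x,R_k)\le1/M$ if $\Lambda_{1.5R_k}(x)$ is entirely white or entirely black;

\noindent\textbf{(b)} $\psi_k^\leftarrow(x)\le\delta$ on a wall between a white and a black square;

\noindent\textbf{(c)} $\psi_k(x,R_k)\le L_1$ in all cases.
\end{theorem}

Let $k=1$. For (a), extend $v$ to the plane within the same range. Since $\eps_0\le w_1/4$, the operator $H_v$ has a gap of size $w_1/4$ on each side of $0$, so (a) follows from the Combes--Thomas estimate and (LOC). Part (b) is (WALL), since $\eps_0\le\alpha(w_1/2)$ for large $M$. Part (c) follows from \eqref{triv} below.

We now assume (a)--(c) at level $k$. In (COV) we use three standard kinds of pieces:
\begin{itemize}
\item \emph{plain} pieces, which are annuli as in (a) and cost at most $1/M$;
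\item \emph{backward} pieces, which cost at most $\delta$ by (b), and are available where $\partial\Omega$ crosses a wall perpendicularly with $d$ pointing into $\Omega$;
\item \emph{absorbed} pieces, which are annuli on which $U\ge\eta_{k+1}$, and cost $\preceq0$.
\end{itemize}

\begin{lemma}\label{channel}
If $x$ is the midpoint of the common side of a white and a black $k$-square, then $\psi_k(x,100R_k)\le1+3\delta$ and $\psi_k(x,R_k)\ge\frac12$.
\end{lemma}

\begin{proof}
Consider two consecutive such pairs of squares, black on the same side, with midpoints $x$ and $x'=x-L_kd$. We claim that
\begin{equation}\label{cons}
\psi_k(x,100R_k)\le\psi_k(x',R_k)+\tfrac52\delta .
\end{equation}
Use $R_k$ as the unit of length, $x$ as the origin, and $d$ as the first axis. Let $A=[\Lambda_{100}]$. Write $[\Lambda_{120}^c]=D_1+D_2$, where $D_1$ comes from the bricks that meet $[60,70]\times[-59,59]$.

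Apply (COV) with $\Omega=[-55,65]\times[-55,55]$. The wall is crossed at $(-55,0)$ by a backward piece, and at $(65,0)$ by pieces absorbed in $D_1$. The others are plain. Hence $\Psi(A,D_2|D_1)\le\delta+C/M$.

Next let $A'=[\,[-990,50]\times[-50,50]\,]$ and $D'=[([-1010,60]\times[-60,60])^c]$. By (MON) and (SYM),
\[
\Psi(A,D_1|D_2)\preceq\Psi(A',D')=\Psi(D',A').
\]
Apply (COV) with $\Omega=([-1000,55]\times[-55,55])^c$. We need a backward piece at $(55,0)$, the annulus at $x'$, and plain pieces. Together with \eqref{sub} this gives \eqref{cons}.

The two annuli in \eqref{cons} depend on different pairs of squares. Giving the values $\pm B/2$ to one pair or to the other, and using (WALL), we obtain the two assertions.
\end{proof}

In the next two lemmas the unit of length is $L_k$. A \emph{node} consists of a $k$-brick and its six neighbors, with $v$ constant on each. The central value lies in $[e_k^-,e_k^+]$. The left and right values lie in $[e_k^++15w_k,e_k^++20w_k]$, and the other four in $[e_k^--20w_k,e_k^--15w_k]$. Let $\cT\subset\R^7$ be this box of values.

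Center the node at $0$. It contains four horizontal walls, with midpoints $(\pm\frac32,\pm\frac12)$. We assume that $d$ points to the right on the upper ones, hence to the left on the lower ones; otherwise all constructions below are reflected. Put $x_0=(-\frac32,\frac12)$ and
\begin{gather*}
A=[\Lambda_{R_k}(x_0)],\qquad D=[([-1.9,1.9]\times[-1.4,1.4])^c],\\
U_1=[\Lambda_{0.1}((1.7,\tfrac12))],\qquad U_2=[\Lambda_{0.1}((-1.7,-\tfrac12))] .
\end{gather*}
In $\Lambda=\,]-1.95,1.95[\,\times\,]-1.45,1.45[$ define $\Psi_{\rm h}=\Psi(A,D|U_2)$ and $\Psi_{\rm v}=\Psi(A,D|U_1)$. These are functions on $\cT$. They do not depend on the position of the node, and the construction may be rotated by $\pi$. Indeed, translations between centers of $k$-bricks, and rotations by $\pi$ about them, preserve the law of the lower layers and preserve $H_B$ up to a gauge transformation.

\begin{lemma}\label{dich}
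We have $\min\{\Psi_{\rm h},\Psi_{\rm v}\}\le2^{-s}(1+7\delta)$ on $\cT$.
\end{lemma}

\begin{proof}
With all four contacts present, let $X,Y,Z$ be the conductances from $A$ to $U_1,U_2,D$. By (MON) and Lemma~\ref{channel}, $\E(X+Y+Z)^s\preceq1+3\delta$. Apply (COV) with $\Omega=[-1.7,1.7]\times[-1,1]$. Two walls are crossed by absorbed pieces and two by backward pieces, so $\E Z^s\le3\delta$. By (MON) and concavity,
\[
\Psi_{\rm h}+\Psi_{\rm v}\preceq\E(X+Z)^s+\E(Y+Z)^s\le2^{1-s}\,\E(X+Y+2Z)^s\preceq2^{1-s}(1+6\delta).\qedhere
\]
\end{proof}

Let $\cT_{\rm h}$ and $\cT_{\rm v}$ be the sets on which $\Psi_{\rm h}$, respectively $\Psi_{\rm v}$, satisfies this bound. One of them has at least half the measure of $\cT$.

Let $K\ge10$ and $\rho=100K$. A \emph{horizontal chain} is a graph ball of $k$-bricks of radius $\rho$, centered at $0$, colored as follows. All bricks are white except in the central row. In that row the bricks centered at $(12j,0)$ are gray and the others are black. In a \emph{vertical chain} all bricks are black except those that touch the vertical axis. Of these, the ones centered at $(0,12j)$ are gray and the others are white.

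The chain is \emph{tuned} if its values lie in the three ranges prescribed for nodes, and its nodes in $\Lambda_{60K}$ satisfy the following. In a horizontal chain, those to the right of $0$ belong to $\cT_{\rm h}$, and so do those to the left after rotation by $\pi$. In a vertical chain, those below $0$ belong to $\cT_{\rm v}$, and so do those above after rotation. Distinct nodes involve distinct bricks.

\begin{lemma}\label{chain}
For a tuned chain, $\Psi([\Lambda_6],[\Lambda_{60K}^c])\le3\varrho^K$.
\end{lemma}

\begin{proof}
Let $y$ be either of the two points on the axis of the chain with $|y|=12K+18$. By (COV) with $\Omega=\Lambda_{2|y|}$, up to plain pieces it suffices to show that
\begin{equation}\label{arm}
\Psi\bigl([\Lambda_6(y)],[\Lambda_{24(K+1)}(y)^c]\,\big|\,[\Omega^\circ]\bigr)\preceq\varrho^K .
\end{equation}
By rotation we may assume that $y$ is to the right of $0$, or below $0$. Insert frames of width one along $\partial\Lambda_{24i}(y)$, $i=1,\dots,K$. By (SER), the left side of \eqref{arm} is at most $(\frac32)^{sK}$ times a product of $K+1$ factors.

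We bound the $i$-th factor, $0\le i\le K$, by (COV). The boundary of $\Lambda_{24i+12}(y)$ meets the axis at a point deep in $\Omega^\circ$, where pieces are absorbed, and at the center of a node outside $\Omega$. We modify this square near that node, using the coordinates of the node.

In the horizontal case, move the side to the line $x_1=-\frac32$. It then crosses the wall at $x_0$, where we use the piece $\Psi_{\rm h}$, and the wall at $(-\frac32,-\frac12)$, where we use a backward piece.

In the vertical case, replace the segment between $(\pm\frac32,0)$ by a detour through $(\pm\frac32,1)$. It crosses the wall at $x_0$, where we use $\Psi_{\rm v}$, and the wall at $(\frac32,\frac12)$, where we use a backward piece.

In both cases the required absorber, $U_2$ or $U_1$, lies well inside the modified square, and all remaining pieces are plain. So each factor is at most $2^{-s}(1+9\delta)$, and \eqref{arm} follows.
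\end{proof}

If $v$ is a $(k+1)$-background, then $v+\eps_kV_k$ is a $k$-background. The costs $\psi_k$ for the latter are random variables depending on the layer $k$.

\begin{lemma}\label{ins}
There are absolute constants $\gamma,c,\ell_0>0$ such that, if $\theta\ge1-\gamma/2$, we can choose $e_{k+1}^\pm$ with $|e^\pm_{k+1}-e_k^\pm|\le w_k$ and with the following property. Let $\ell_0L_k\le R\le L_{k+1}/2$, and let $v$ be a $(k+1)$-background with $v\le e^-_{k+1}$ on $\Lambda_{1.5R}(x)$. Then
\begin{equation}\label{Phi}
\P\{\psi_k(x,R)>\Phi(R)+M^{-10}\}\le\Phi(R):=\exp(-(R/L_k)^c).
\end{equation}
This remains true if we condition on $\omega_b\le-q$ for all $k$-bricks $b$ that meet a given horizontal or vertical segment. The same holds if $v\ge e_{k+1}^+$, with the condition $\omega_b\ge q$.
\end{lemma}

\begin{proof}
Suppose that $\cT_{\rm h}$ has at least half the measure of $\cT$. In the other case exchange the colors and use vertical chains. Put $e^-_{k+1}=e_k^-+\gamma w_k$, with $\gamma<1$ to be chosen. Then $e^+_{k+1}=e^-_{k+1}+\theta w_k\ge e_k^++\gamma w_k/2$.

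We first find, for each color, an absolute $\ell$ such that
\begin{equation}\label{start}
\P\{\psi_k(x,\ell L_k)>10^{-12}\}\le10^{-12}.
\end{equation}
Let $m$ be given by (PERC) for $\delta_*=10^{-13}$, and fix $K$ with $3m\varrho^K\le10^{-13}$.

Let $v\le e_{k+1}^-$. Call a brick \emph{nominally white} if $\omega_b\le-\gamma q$; such a brick is white. The conditioned bricks are white in any case, and we give them independent nominal colors with the unconditioned law. Take the horizontal chain as the pattern. Choose a $\Delta$-net whose balls avoid the given segment and the sides of the $(k+1)$-squares. Then $v$ is constant on each ball.

Consider a ball whose nominal colors show the pattern. If $v\ge e_k^--10w_k$ on it, mark its center when the ball is a tuned chain. The values required for this are compatible with the nominal colors, and lie within $31w_k<\eps_k$ of $v$. If $v<e_k^--10w_k$, mark the center when its own variable lies in $[0,q]$, which makes that brick white. Given the nominal colors the marks are independent, and each has probability at least some $p_0>0$ that depends only on $K$ and $q$.

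Now (PERC) gives $\Delta$ and $\ell$. Its event involves boundedly many bricks. So we can fix $\gamma$ so small that, for the nominal colors, the circuit exists with probability at least $1-10^{-12}$. Join consecutive bricks of the circuit through the midpoints of their common sides, and apply (COV) to the enclosed region. Each active center that is not white is covered by the piece in Lemma~\ref{chain}, and the rest by at most $C\ell^2$ plain pieces. This proves \eqref{start}.

If $v\ge e^+_{k+1}$, a brick is black when $\omega_b\ge-\gamma q/2$. This is supercritical percolation, so for large $\ell$ a black circuit exists with the required probability \cite{Ke}. Again \eqref{start} follows.

Next suppose that $\P\{\psi_k(\cdot,R)>t\}\le p$, and consider an annulus of size $1000R$. Draw three equally spaced square curves between its source and its drain, and cover each by at most $10^5$ annuli of size $R$. The three families are independent. Except with probability $3(10^5p)^2$, two of them consist of annuli of cost at most $t$. In that case, (SER) with a frame between the two curves, followed by (COV), gives $\psi_k\preceq2(10^5t)^2$. Starting from \eqref{start}, we get \eqref{Phi} along the sizes $1000^j\ell L_k$. One more use of (COV) gives it for all $R$, after decreasing $c$.
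\end{proof}

We set $\theta_0=1-\gamma/2$.

\begin{proof}[Proof of Theorem~\ref{window}]
Let $R=R_{k+1}$. By (MON) at level $k+1$, the costs in (a)--(c) at level $k+1$ are $\preceq$ the average over the layer $k$ of
\[
\Psi^*=\Psi_k\bigl([\Lambda_{1.01R}(x)]_k,[\Lambda_{1.19R}(x)^c]_k\,\big|\,U\bigr).
\]
Here $U=0$ in (a) and (c), while in (b) $U=\eta_{k+1}\eta_k^{-1}[\{(y-x)\cdot d\ge0.3R\}]_k$. By (COV) and (c) at level $k$, we always have $\Psi^*\le CML_1$. As $L_1=M^{J+1}$, events of probability $\exp(-M^c)$ can therefore be neglected.

For (a), cover a square curve between the source and the drain by $C$ annuli of size $R/100$, and use Lemma~\ref{ins}.

For (c), a $k$-square is gray with probability at most $q/2$, independently for distinct bricks. If $q$ is small, a Peierls argument shows that, except with probability $\e^{-cM}$, the source is surrounded by a circuit of non-gray squares, consecutive ones sharing a side. Follow it through the midpoints of these sides. In (COV), use Lemma~\ref{channel} at each change of color and plain pieces elsewhere. Then $\Psi^*\le CM^2$, which gives (c).

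For (b), place $c\sqrt M$ concentric frames of width $\sqrt ML_k$ between the source and the drain, at mutual distances $\sqrt ML_k$. In each frame consider $c\sqrt M$ rectangles $\Omega$ whose boundaries lie in its middle third, and which differ only in the position of the upstream side. These positions are $4L_k$ apart. Each upstream side runs through centers of $k$-squares and crosses the wall between two distinct bricks.

Call $\Omega$ \emph{pinched} if, along its upstream side, the first $\ell_1$ squares on the white side of the wall have $\omega_b\le-q$, and the first $\ell_1$ on the black side have $\omega_b\ge q$. These events are independent and have probability at least $3^{-2\ell_1}$. If $\Omega$ is pinched, cover this part of $\partial\Omega$ by one backward piece and $C\ell_1$ plain pieces. Cover the downstream crossing of the wall by absorbed pieces. Cover the rest by annuli whose size is half their distance from the wall, or $\sqrt ML_k/10$ if that is smaller.

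Except at the largest size, there are boundedly many of these annuli in each dyadic range of sizes. Hence, for a large absolute $\ell_1$, the sum of $\Phi$ over them is at most $\delta$. By Lemma~\ref{ins}, given that $\Omega$ is pinched, the total cost of its pieces is at most $3\delta$ with probability at least $1-\delta$.

The number of pinched rectangles in a frame is at least half its mean with probability close to one. The expected number of pinched rectangles of cost above $3\delta$ is at most $\delta$ times that mean. So each frame contains a rectangle of cost at most $3\delta$ with probability at least $\frac12$, independently of the other frames. Except with probability $\e^{-c\sqrt M}$, two frames do. Then (SER) and (COV) give $\Psi^*\preceq(\frac32)^s9\delta^2\le\delta/2$. This proves (b).
\end{proof}

\section{The rules for conductances}\label{srules}

Constants may now depend on $B$, $N$, $\lambda$ and $\theta$.

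\subsection{Scattering and locality}
Let $W=\sum_jW_j$ be a nonzero sum of contacts. By unique continuation $G=(H_v-iW)^{-1}$ exists, and it is Hilbert--Schmidt. The identity $\operatorname{Im}G=GWG^*=G^*WG$ shows that
\[
\bigl(\delta_{jl}+2iW_j^{1/2}GW_l^{1/2}\bigr)_{j,l}
\]
is unitary. In particular $\norm{W^{1/2}GW^{1/2}}\le1$. We write $t_{DA}=2iD^{1/2}GA^{1/2}$, so that $g=\norm{t_{DA}}_2^2$. If $W=A+D$, then $g(A,D)$ and $g(D,A)$ both equal $4\tr(D\operatorname{Im}G)-4\tr(DGDG^*)$. This is (SYM).

Let $V_\infty$ be the supremum norm of the potential. Replacing $H_v$ by $\max\{H_v,1\}$ is a perturbation of rank at most $C|\Lambda|(1+V_\infty)$, after which $\norm G_2^2$ obeys the same bound. Since $t_{DA}$ is a contraction,
\begin{equation}\label{triv}
g\le C|\Lambda|(1+V_\infty).
\end{equation}

Suppose that $W\ge\eta_{k+1}$ and $(H_v-iW)u=0$ on the $L_{k-1}$-neighborhood $S'$ of a set $S$. As $\eta_{k+1}L_{k-1}\ge L_k^{1/4}$ for large $J$, the Combes--Thomas estimate gives
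\begin{equation}\label{CT}
\norm{\chi_Su}+\norm{\chi_S(-i\nabla-\mathbf A)u}\le\zeta\norm{W^{1/2}\chi_{S'}u},\qquad \zeta=\exp(-L_k^{1/5}),
\end{equation}
where $\mathbf A$ is the vector potential. The same holds for the adjoint equation.

Now let $W\ge\eta_{k+1}$ on a frame $F$, and let $f$ be supported on one side of it. Let $G'$ be the Dirichlet resolvent on that side together with the adjacent third of $F$, extended by zero. Take a smooth cutoff $\chi$ that drops from $1$ to $0$ in the middle of this third. Then $Gf=\chi G'f-G[H_v,\chi]G'f$, and \eqref{CT} gives
\begin{equation}\label{loc}
\norm{W^{1/2}(G-G')f}\le\zeta^{1/2}\norm{W^{1/2}\chi_FG'f} .
\end{equation}
The same holds for the adjoints, and also if $\Lambda=\R^2$. Summing over an orthonormal basis and using \eqref{triv} for $G'$ proves (LOC).

\subsection{Closing a contact}
Let $W=A+D+U+C$, where $C$ is a contact, and let $r=1+2iC^{1/2}GC^{1/2}$. Replace the term $-iC$ by $\tau C$ with $\tau\in\R$. As in \cite{O}, the resolvent identity gives the new resolvent as
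\begin{equation}\label{close}
G_z=G+2iz\,GC^{1/2}(1-zr)^{-1}C^{1/2}G,\qquad z=\frac{\tau+i}{\tau-i}.
\end{equation}
So the new transmission operator is $t_z=t_{DA}+z\,t_{DC}(1-zr)^{-1}t_{CA}$. If $\tau$ has the standard Cauchy law, then $z$ is uniform on the circle; we denote this average by $\langle\cdot\rangle$. Unitarity gives $t_{DC}^*t_{DC}\le1-r^*r$, hence $\sum_j\norm{t_{DC}r^jt_{CA}}_2^2\le\norm{t_{CA}}_2^2$. By subharmonicity and Jensen's inequality,
\begin{equation}\label{sandwich}
g(A,D|U+C)^s\le\bigl\langle\norm{t_z}_2^{2s}\bigr\rangle\le g(A,D+C|U)^s .
\end{equation}
Taking adjoints gives the same upper bound with $g(A+C,D|U)^s$.

Adding $\tau C$ amounts to shifting at most $M^7$ of the variables $\omega_b$. If $|\tau|\le L_k^{1/4}$, each is shifted by at most $ML_k^{-1/4+1/100}$, because the relevant $\eps_j$ exceed $L_k^{-1/100}$. The change in their law, in total variation, is at most the sum of the shifts. The remaining $\tau$ have probability at most $L_k^{-1/4}$. Using \eqref{triv} and $s\le\frac1{100}$, we find
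\begin{equation}\label{TV}
\E\bigl\langle\norm{t_z}_2^{2s}\bigr\rangle=\Psi(A,D|U)+O(M^{10}L_k^{-0.22}).
\end{equation}
We fix $J$ so large that this error is $O(M^{-20})$ even after multiplication by $M^3$ and by the $s$-th power of \eqref{triv}. Now (MON) follows from \eqref{sandwich}.

To prove (COV), replace $A$ by $[\Omega]$. Write $[\Omega]=A_0+\sum_jA_j$, where $A_j\le[S_j]$ comes from bricks that meet the $R_k/10$-neighborhood of $\partial\Omega$, and $A_0$ from the remaining bricks. The contribution of $A_0$ is negligible, by \eqref{CT} applied to $u=G^*D^{1/2}f$. The contribution of $A_j$ is $\Psi(A_j,D|U+[\Omega]-A_j)$, which (MON) bounds by the $j$-th piece.

\subsection{The series law}

\begin{lemma}\label{series}
Let $r$ be a contraction, let $X$ and $Y$ be Hilbert--Schmidt, and let $0<\sigma<1$. Then
\[
\bigl\langle\norm{X(1-zr)^{-1}Y}_2^\sigma\bigr\rangle\le C_\sigma(\norm X_2\norm Y_2)^\sigma,
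\]
and $C_\sigma\le(\frac32)^{\sigma/2}$ if $\sigma$ is small.
\end{lemma}

\begin{proof}
By Fatou's lemma it suffices to average over circles of radius less than one. Let $f(z)=\int(1-zy)^{-1}\,\di\mu(y)$, where $\mu$ is a complex measure on the unit circle with $\norm\mu=1$. We claim that
\begin{equation}\label{mahler}
\langle\log|f|\rangle\le0 .
\end{equation}
We have $f=(u_1,(1-zy)^{-1}u_2)$ for unit vectors $u_1,u_2\in L^2(|\mu|)$. The case of a point mass is trivial. Otherwise compress $(1-zy)^{-1}$ to a two-dimensional space containing $u_1$ and $u_2$. The compression has real part at least $\frac12$ and equals $1$ at $z=0$. So it is $(1-P(z))^{-1}$, with $P$ analytic, $\norm P\le1$ and $P(0)=0$. Hence
\[
f=\frac{(u_1,u_2)-(u_1,(\adj P)u_2)}{\det(1-P)},\qquad\norm{\adj P}=\norm P .
\]
The denominator has no zeros and equals $1$ at $0$, so its logarithmic mean vanishes. By Littlewood's subordination theorem \cite{Du}, the logarithmic mean of the numerator is at most that of $(u_1,u_2)-z$ on the unit circle, which is $0$. This proves \eqref{mahler}.

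For $t>0$, the function $f+t\e^{i\phi}$ comes from a measure of norm at most $1+t$. Averaging \eqref{mahler} over $\phi$ gives $\langle\log\max\{|f|,t\}\rangle\le t$. Kolmogorov's inequality \cite{Du} says that $\langle|f|^\sigma\rangle\le k_\sigma<\infty$ for $\sigma<1$. Expanding in $\sigma$, the two bounds give $\langle|f|^\sigma\rangle\le1+\sigma t+C_t\sigma^2$ for $\sigma\le\frac14$. Thus we may take $k_\sigma^{1/\sigma}\to1$ as $\sigma\to0$.

By unitary dilation, $(1-zr)^{-1}=\int(1-zy)^{-1}\,\di Q(y)$ with a positive operator measure $Q$ of mass one. By the Cauchy--Schwarz inequality, $X\,\di Q\,Y$ has Hilbert--Schmidt variation at most $\norm X_2\norm Y_2$. We may assume that $X$ and $Y$ have finite rank. Pair this measure with a standard complex Gaussian matrix, and let $\mathcal N$ be a standard complex Gaussian variable. The resulting scalar measure has expected norm at most $\E|\mathcal N|\,\norm X_2\norm Y_2$. Its transform at $z$ has the law of $\mathcal N\norm{X(1-zr)^{-1}Y}_2$. So we may take
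\[
C_\sigma=k_\sigma\,\frac{(\E|\mathcal N|)^\sigma}{\E|\mathcal N|^\sigma}.
\]
As $\sigma\to0$, we get $C_\sigma^{2/\sigma}\to\frac\pi4\e^{\gamma_E}<1.4$, where $\gamma_E$ is Euler's constant.
\end{proof}

We fix $s\le\frac1{100}$ with $C_{2s}\le(\frac32)^s$. To prove (SER), take $C=[F]$ in \eqref{close} and \eqref{TV}. By \eqref{loc}, $t_{DA}$ is negligible. Also by \eqref{loc}, $t_{CA}$ and $t_{DC}$ can be computed, up to negligible errors, in two domains separated by the middle third of $F$, and they are then independent. Lemma~\ref{series} gives
\[
\Psi(A,D|U)\preceq(\tfrac32)^s\,\Psi(A,C|U+D)\,\Psi(C,D|U+A),
\]
and (MON) completes the proof.

\subsection{A wall in a spectral gap}
We prove (WALL), for each realization of the lower layers. By \eqref{loc} we may work in the plane, with an infinite wall along $x_2=0$ and the annulus centered at $0$. Let $H_0$ be $H_v$ without the lower layers.

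In the Landau gauge $H_0$ is a direct integral of one-dimensional operators $h(p)$, with simple eigenvalues. Since $|v_\pm|\le B$, only the $n$-th eigenvalue can vanish. It runs between the limits $-v_+$ and $-v_-$. Its derivative is a fixed multiple of the expectation of the derivative of the smoothed step, so it never vanishes and has a sign independent of $n$ and $v_\pm$. Hence there is one simple zero, with a corresponding solution $u_0$ of $H_0u_0=0$. We define $d$ as the direction of its group velocity, and take $d$ as the first axis.

In a strip $|\operatorname{Im}p|\le\mu$, the only singularity of $h(p)^{-1}$ is a simple pole with residue of rank one. Integration along the two edges of the strip gives two inverses $G^0_\pm$ of $H_0$, whose difference has range $\mathbb Cu_0$. Invertibility in these exponentially weighted spaces is stable under small changes of the weight and of the operator. So there are $\mu',\alpha>0$ such that, for every complex potential $Z$ with $|Z|\le2\alpha$, the operator $H_0+Z$ has inverses $G_\pm$ with
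\begin{equation}\label{Gpm}
\norm{\chi_xG_\pm\chi_y}_2\le C\e^{\pm\mu(x_1-y_1)-\mu'|x-y|}.
\end{equation}
By compactness the constants are uniform for $w\le|v_\pm|\le B$.

For $t\in\R$ let $\norm u_t=\norm{\e^{-\mu|x_1-t|+\mu'|x_2|/2}u}$. The operator $T_t=G_+^0\chi_{x_1>t}+G_-^0\chi_{x_1<t}$ is a right inverse of $H_0$, bounded in this norm together with its magnetic gradient. Let $\Theta_t$ be a smooth increasing step at $x_1=t$. A solution of $H_0u=0$ of finite norm equals $(G_+^0-G_-^0)[H_0,\Theta_t]u$, so it is a multiple of $u_0$.

Therefore $(H_0+Z)u=0$ is equivalent to $u+T_tZu\in\mathbb Cu_0$. The solutions form a line, and for each $t$ they are within relative distance $O(\alpha)$ of a multiple of $u_0$ in $\norm\cdot_t$. The same line is obtained if the weight in $x_2$ is omitted. For small $\alpha$, the flux $j(t)=(u,i[H_0,\Theta_t]u)$ thus satisfies
\begin{equation}\label{flux}
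j(t)\asymp\norm u_t^2,\qquad j(t)-j(t')=-2\bigl(u,(\Theta_t-\Theta_{t'})(\operatorname{Im}Z)u\bigr).
\end{equation}
Along a stretch where $\operatorname{Im}Z\asymp\mp\eta_k$ near the wall, $j$ therefore decays, respectively grows, exponentially at a rate $\asymp\eta_k$.

Let $Z$ consist of the lower layers and $-i(A+D+U)$. Then $j$ is nonincreasing, so no nonzero solution decays upstream. For compactly supported $f$, the difference $Gf-G_+f$ is such a decaying solution. Hence $G=G_+$.

By \eqref{Gpm}, the blocks $\chi_xG\chi_y$ with $x_1\le y_1$ decay exponentially in $|x-y|$. For $x_1>y_1$ write $G=G_-+(G_+-G_-)$. The first term decays exponentially. The second has rank one, and its blocks are bounded by $C\e^{-\mu'|x_2|/2}(j(x_1)/j(y_1))^{1/2}$. So $t_{DA}$ is, up to a negligible error, an operator of rank one with range in the downstream part of the drain. As it is a contraction, $g\preceq1$. With the absorber of $\psi_k^\leftarrow$, the ratio of the fluxes is at most $\e^{-c\eta_kR_k}$, and $g$ is negligible.

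For the lower bound take $\operatorname{Im}Z=A-D$. Let $u$ be the corresponding solution and $f=A^{1/2}u$. By \eqref{flux}, the flux grows by a factor $\e^{c\eta_kR}$ across the source, and it decays in the downstream part of the drain. So $u$ is negligible compared with $\norm f$ at depth $c'R$ inside the drain, for small $c'>0$. Let $\chi$ cut off $u$ at that depth. Then
\[
(H_v-iA-iD)\chi u=-2iA^{1/2}f+[H_v,\chi]u .
\]
Up to negligible errors this gives $D^{1/2}\chi u=-t_{DA}f$, and its scalar product with $\chi u$ gives $\norm{D^{1/2}\chi u}=\norm f$. Hence $1\preceq g$, and (WALL)\ is proved.

\section{Percolation with a bounded number of enhancements}\label{sperc}

We prove (PERC); we may assume $p_0\le\frac12$. Four crossings can be glued into a circuit, so it suffices to treat one rectangle of fixed shape, say $\mathcal R=[0,T\ell]\times[0,3\ell]$.

Take $x_-\in[\ell,2\ell]$ and $x_+\in[(T-2)\ell,(T-1)\ell]$. Call a site \em $j$-reached \em if it is joined to $\{x_1\le x_-\}$ by a path in $\mathcal R$ of white sites and at most $j$ active centers. Let $\mathcal E_j$ be the event that some site with $x_1\ge x_+$ is $j$-reached. We will show that, as $\ell\to\infty$,
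\begin{equation}\label{round}
\P(\mathcal E_{j+1}^c)\le(1-c_0)\P(\mathcal E_j^c)+o(1),\qquad j\le m,
\end{equation}
where $c_0>0$ depends only on $T$. This suffices.

Let $X_j$ be the largest abscissa of a $j$-reached site. Let $Y$ be the smallest abscissa of a site joined to the right side of $\mathcal R$ by a white path. By averaging, we can choose first $x_-$ and then $x_+$ so that, with probability $1-o(1)$,
\begin{equation}\label{margin}
|Y-x_-|>100\Delta,\qquad|X_j-x_+|>100\Delta\quad(j\le m).
\end{equation}

If $\Delta/\rho$ is large, each center $z$ has a graph ball $\mathcal D_z$, of radius between $10\Delta$ and $11\Delta$, whose outermost ring and the next ring meet no pattern ball. Call $z$ \emph{ready} if $\mathcal D_z$ lies in the interior of $\mathcal R$, strictly between the lines $x_1=x_\pm$, and making it white produces $\mathcal E_j$. Let $\mathcal Z$ be the number of ready centers.

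\emph{Step 1: there are often many ready centers.} Reveal the sites with $x_1\le x_-$, the $j$-reached sites, and their neighbors. Whenever a site of a pattern ball is revealed, reveal the whole ball and its mark. The revealed set $\mathcal S$ is connected, and the colors outside it are still independent and critical. Each site of $\mathcal S$ is within distance $2\rho+1$ of a $j$-reached site or of $\{x_1\le x_-\}$.

Condition on this exploration, and suppose that $\mathcal E_j$ fails. By the Russo--Seymour--Welsh theorem \cite{Ke}, with probability at least $c_0$ the corridor $\ell\le x_2\le2\ell$ contains a white path from the right side to a neighbor of $\mathcal S$. Explore the interface from the lower right corner of the corridor, with a white boundary on the right and a non-white one below. On this event it meets $\mathcal S$, at a point $y$, before it meets the top of the corridor.

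The interface and a path in $\mathcal S$ from $y$ to the left side cut $\mathcal R$ in two. On the white side of the interface, all sites revealed outside $\mathcal S$ are white and joined to the right side. Complete the unrevealed colors to a critical configuration, independently. Each dyadic annulus around $y$, with radius between $100\Delta$ and $\ell/10$, contains a white circuit with probability at least $c$, independently of the others. Such a circuit has an arc on the white side that joins the interface to $\mathcal S$.

So the white cluster of the right side touches $\mathcal S$ at a number of well separated points that tends to infinity in probability. Under \eqref{margin}, there is a ready center near each of them. Thus for every fixed $\mathcal Z_0$,
\begin{equation}\label{many}
\P(\mathcal E_j^c,\ \mathcal Z\ge\mathcal Z_0)\ge c_0\P(\mathcal E_j^c)-o(1).
\end{equation}

\emph{Step 2: surgery.} Suppose that $\mathcal E_{j+1}$ fails and $z$ is ready. Then there are white sites $y_1,y_2$ in the ring just outside $\mathcal D_z$ that are joined to $\{x_1\le x_-\}$ and to $\{x_1\ge x_+\}$, respectively. These two paths avoid $\mathcal D_z$ and use at most $j$ active centers in total. The sites $y_1,y_2$ are neither equal nor adjacent, since $\mathcal E_j$ fails.

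From each $y_i$ step into the hexagon $\mathcal D_z$, parallel to the radius through the nearest corner. If $y_1$ and $y_2$ are close to each other, use the same corner for both. The two sites so obtained are neither equal nor adjacent. Moreover, every neighbor of the $i$-th site outside $\mathcal D_z$ is equal or adjacent to $y_i$. Repeat this step once. Then continue by two non-adjacent paths, which stay off the outermost ring, to the two white halves of a pattern placed at $z$, each path touching only its own half. Make these paths white and the rest of $\mathcal D_z$ outside the pattern non-white. Mark $z$, and unmark the other centers in $\mathcal D_z$.

The new configuration lies in $\mathcal E_{j+1}$. If the mark at $z$ is removed it does not, because the two white sets in $\mathcal D_z$ are then dead ends attached at $y_1$ and $y_2$. So the mark at $z$ is pivotal for $\mathcal E_{j+1}$. A configuration in $\mathcal E_{j+1}$ has at most $j+1$ pivotal marks, since they all lie on any path realizing the event. The surgery is therefore boundedly many to one, and it changes probabilities by a bounded factor. Hence
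\[
\E\{\mathcal Z;\ \mathcal E_{j+1}^c\}\le C(m,\Delta,p_0),
\]
uniformly in $\ell$. Together with \eqref{many}, letting $\ell\to\infty$ and then $\mathcal Z_0\to\infty$, this proves \eqref{round}.

\section{Localization and the critical energy}\label{sproof}

Define $E_n=B_n+\lim_ke_k^-$. By Theorem~\ref{window},
\begin{equation}\label{En}
|E_n-B_n-e_k^\pm|\le\frac{2q\eps_k}{1-\theta},
\end{equation}
and $E_n$ lies in the interior of $\cB_n$. Constants may now depend on $M$, but not on $k$. We write $H_\Lambda$ for the Dirichlet restriction of $H$ to a square $\Lambda$, and also allow $\Lambda=\R^2$ when $\kappa>0$.

For a $k$-brick $b$ let $A_b=\eta_{k+1}\varphi*\chi_b$. The uniform law on $[-1,1]$ is at most $4$ times its convolution with a Cauchy law of width at most one. So in the expectation of a nonnegative quantity we may add $\tau_bA_b$ to $H$, with independent Cauchy variables $\tau_b$, at the price of a factor $4$ per brick. Formula \eqref{close} then holds on the direct sum of the contacts, with $z$ replaced by a diagonal unitary. The law of this unitary is invariant under a common phase, so Lemma~\ref{series} applies. We call this \emph{opening} the bricks.

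Open the $k$-bricks within graph distance two of $x$ or $y$. For the opened resolvent, \eqref{loc} bounds $\norm{W^{1/2}G\chi_x}_2$ and $\norm{\chi_yGW^{1/2}}_2$ by $L_k^C$. Hence, for any deterministic absorption $0\le U\le C$, any $\Lambda$ and any $E$ in a bounded set,
\begin{equation}\label{apriori}
\E\norm{\chi_y(H_\Lambda-E-iU)^{-1}\chi_x}_2^{\sigma}\le L_k^C,\qquad\sigma\le\tfrac12 .
\end{equation}
Only the layer $k$ is averaged here.

\begin{lemma}\label{fm}
If $|E-B_n|\le B/2$ and $|E-E_n|\ge2\eps_k/(1-\theta)$, then for $0\le\kappa\le1$,
\[
\E\norm{\chi_y(H_\Lambda-E-i\kappa)^{-1}\chi_x}_2^{2s}\le L_k^C\exp\bigl(-c\min\{|x-y|,\dist(x,\partial\Lambda)\}/L_k\bigr).
\]
\end{lemma}

\begin{proof}
For $\kappa\ge\eta_{k+1}$ this is the Combes--Thomas estimate, so let $\kappa<\eta_{k+1}$. Condition on the layers above $k$. By \eqref{En}, the $k$-background is either white everywhere or black everywhere, whatever the layer $k$ is. For a finite set $\cU$ of $k$-bricks let $G_\cU$ be the resolvent with absorption $\kappa+\sum_{b\in\cU}A_b$, and set
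\[
f(b)=\sup_{\cU\ni b}\E\norm{\chi_yG_\cU A_b^{1/2}}_2^{2s}.
\]
By \eqref{apriori}, $f\le L_k^C$.

Let $b$ be at distance at least $200L_k$ from $y$ and from $\partial\Lambda$. Let $\mathcal F$ be the set of $k$-bricks that meet the frame $\Lambda_{100L_k}\setminus\Lambda_{20L_k}$ centered at $b$, and put $A_{\mathcal F}=\sum_{b'\in\mathcal F}A_{b'}$. Note that $|\mathcal F|\le10^4$. Open the bricks of $\mathcal F\setminus\cU$, and let $G=G_{\cU\cup\mathcal F}$. By \eqref{close} and Lemma~\ref{series}, the expectation in $f(b)$ is at most an absolute constant times
\[
\E\Bigl\{\norm{\chi_yGA_b^{1/2}}_2^{2s}+\norm{\chi_yGA_{\mathcal F}^{1/2}}_2^{2s}\,\norm{A_{\mathcal F}^{1/2}GA_b^{1/2}}_2^{2s}\Bigr\}.
\]

We use \eqref{loc} from both sides of the frame. The first term is at most $\zeta^{s/2}\norm{\chi_yGA_{\mathcal F}^{1/2}}_2^{2s}$. In the second term, the first factor is within a factor two of a quantity that depends only on the exterior and the outer third of the frame. The second factor is, up to a negligible error, a function of the interior and the inner third. By (MON) at level $k+1$, (COV), and Theorem~\ref{window}(a), its expectation is at most $C/M$ with $C$ absolute. Finally $\E\norm{\chi_yGA_{\mathcal F}^{1/2}}_2^{2s}\le\sum_{b'\in\mathcal F}f(b')$. For large $M$ we obtain
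\[
f(b)\le\tfrac12\max_{b'\in\mathcal F}f(b').
\]
Iteration gives the stated decay for $f$. To pass to the resolvent in the lemma, open the bricks near $x$ once more, and bound the factor containing $\chi_x$ as in \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) We follow \cite{AENSS}. Enlarge $I$ slightly to an open interval, and take $k$ so that Lemma~\ref{fm} holds on it. Let $b$ be a $0$-brick near $x$ and $u_b=\varphi*\chi_b$; these functions form a partition of unity. Let $\phi_j$ be the normalized eigenfunctions of $H_\Lambda$ with eigenvalues in $I$, and set
\[
Q=\sum_j\norm{u_b^{1/2}\phi_j}\,\norm{\chi_y\phi_j},\qquad r_j=\frac{\norm{\chi_y\phi_j}}{\norm{u_b^{1/2}\phi_j}} .
\]
Local traces of spectral projections are bounded, so the Cauchy--Schwarz inequality gives
\[
Q^2\le C\sum_j\norm{u_b^{1/2}\phi_j}^2\min\{1,r_j^2\}.
\]
Let $H'_\Lambda$ be $H_\Lambda$ with $\omega_b$ resampled. If $\phi_j$ has eigenvalue $E$, the eigenvalue equation gives
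\[
r_j\le r(E):=C\norm{\chi_y(H'_\Lambda-E)^{-1}u_b^{1/2}},
\]
and this bound does not depend on $\omega_b$. The eigenvalue increases with $\omega_b$ at the rate $\eps_0\norm{u_b^{1/2}\phi_j}^2$. Changing variables,
\[
\int_{-1}^1Q^2\,\di\omega_b\le C\int_I\mathsf n(E)\min\{1,r(E)^2\}\,\di E ,
\]
where $\mathsf n$ is the spectral shift function between $\omega_b=-1$ and $\omega_b=1$.

By \cite{HKNSV}, the spectral shift function of a bounded, compactly supported perturbation of a magnetic Schr\"odinger operator has an $L^2(I)$ norm that is bounded uniformly in $\Lambda$ and in the bounded background potential. Hence $\E Q\le C(\int_I\E\,r(E)^{2s}\,\di E)^{1/4}$. Apply Lemma~\ref{fm} and let $\Lambda\uparrow\R^2$. Strong resolvent convergence and Fatou's lemma give (i).

(iii) The upper bound follows from Lemma~\ref{fm} with the smallest admissible $k$, for which $L_k\asymp|E-E_n|^{-\nu}$.

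For the lower bound, let $|E-E_n|\le\eps_k/10$. Take two adjacent $k$-squares near the origin that lie in different $k$-bricks but in the same $(k+1)$-square. On them $\eps_k^{-1}\sum_{j>k}\eps_jV_j$ is a constant whose law does not depend on $k$, and has support $[-\frac\theta{1-\theta},\frac\theta{1-\theta}]$. By \eqref{En}, $\eps_k^{-1}(E-B_n-e_k^-)$ stays in a compact subset of the interior of this interval. So with probability at least $c>0$, one square is white and the other is black. By Lemma~\ref{channel}, the annulus of size $R_k$ on their common side satisfies $\E\norm{t_{DA}}_2^{2s}\ge c/2$.

Add a constant absorption $\kappa$. By the resolvent identity and \eqref{apriori}, this expectation changes by at most $\kappa^{2s}L_k^C$. It therefore remains at least $c/4$ for $0<\kappa\le L_k^{-C_1}$, with a suitable $C_1$. By \eqref{loc} we may now replace the Dirichlet square by the plane, keeping $A$ and $D$ boundedly supported.

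Let $\mathsf K$ be the matrix of $(H-E-i\kappa)^{-1}$ between the contacts $A$ and $D$, so that $\operatorname{Im}\mathsf K\ge0$. Then
\[
t_{DA}=2\bigl[(1-i\mathsf K)^{-1}\bigr]_{DA}=2i(1-i\mathsf K_{DD})^{-1}\,\mathsf K_{DA}\,\bigl[(1-i\mathsf K)^{-1}\bigr]_{AA},
\]
and the outer factors are contractions. Splitting $\mathsf K_{DA}$ into unit blocks and using stationarity, we find $x\in\Z^2$ with $|x|\asymp L_k$ and
\begin{equation}\label{lower}
\E\norm{\chi_x(H-E-i\kappa)^{-1}\chi_0}_2^{2s}\ge L_k^{-C}.
\end{equation}
This forces $\xi(E)\ge cL_k/\log L_k$. Taking the largest admissible $k$ completes the proof of (iii).

(ii) Let $\kappa=1/(2T)$. By Plancherel's theorem,
\[
\mathcal M(p,\mathcal X,T)=\frac1{2\pi T}\int\E\norm{\langle x\rangle^{p/2}(H-E-i\kappa)^{-1}\mathcal X(H)\chi_0}_2^2\,\di E .
\]
Take the largest $k$ with $L_k^{C_1}\le2T$, and restrict the integral to $|E-E_n|\le\eps_k/10$. The kernel of $(1-\mathcal X(H))(H-E-i\kappa)^{-1}$ decays faster than any power, uniformly in these $E$ and $\kappa$ \cite{GK2}. This also holds in the Hilbert--Schmidt norm, by interpolation with the local Schatten bound of order $\frac32$. So \eqref{lower} and Jensen's inequality give $\mathcal M\ge c_pL_k^{p-C}/T$, which is (ii).
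\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By (i), the moments $\mathcal M$ are bounded in $T$ when $\mathcal X$ is supported near an energy of $\cB_n\setminus\{E_n\}$. By (ii), $E_n\in\Xi^{\rm DD}$. By (i) and the RAGE theorem there is no continuous spectrum in $\cB_n\setminus\{E_n\}$, hence none in $\cB_n$.

The spectral shift bound used above shows that the integrated density of states is continuous. By (i) and \cite{GK2}, the Fermi projection $P_E$ has $\sum_x|x|\,(\E\norm{\chi_xP_E\chi_0}_2^3)^{1/3}$ locally bounded in $E\le B_N+B$, away from $E_1,\dots,E_N$. For an ergodic Landau Hamiltonian with continuous integrated density of states, the Hall conductance is an integer and is constant on every open interval where this holds \cite{GKS2}. In the gap above $\cB_n$ it equals $n$, and below $\cB_1$ it vanishes \cite{GKS,GKS2}.
\end{proof}

\end{document}
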